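\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{rema}[prop]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[Interior H\"older semi-convexity]{Interior H\"older semi-convexity for solutions of curvature and Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an admissible hypersurface with bounded $\sigma_k$ curvature is automatically semi-convex with a H\"older modulus. The estimate is purely interior. It holds in every Riemannian manifold and for every cone of Caffarelli, Nirenberg and Spruck, and it uses only a gradient bound and an upper bound for the right hand side. In particular, every singularity of a Lipschitz solution has a unique tangent cone, and this cone is convex. An example shows that the H\"older exponent must tend to zero with the dimension in this generality. The main ingredient is a Liouville theorem for approximately convex solutions.
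\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a hypersurface in a Riemannian manifold of dimension $n+1$, with unit outer normal $\nu$ and principal curvatures $\kappa=(\kappa_1,\cdots,\kappa_n)$. We study the interior regularity of solutions of
\begin{align}\label{Equation}
F(\kappa(X))=f(X),\quad \kappa(X)\in\Gamma,\quad X\in M.
\end{align}
As in \cite{CNS3}, $\Gamma\subsetneq\R^n$ is an open convex symmetric cone with vertex at the origin which contains the positive cone. The function $F$ is positive, symmetric, concave and homogeneous of degree one on $\Gamma$, and $F(1,\cdots,1)=1$. The main example is a multiple of $\sigma_k^{1/k}$ on the G\aa rding cone
\begin{align*}
\Gamma_k=\{\lambda\in\R^n:\sigma_1(\lambda)>0,\cdots,\sigma_k(\lambda)>0\}.
\end{align*}
Curvature quotients and the $p$-convex Gauss curvature are further examples. Only an upper bound for $f$ will be used, so right hand sides of the form $f(X,\nu)$ are included.

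Global curvature estimates for the $\sigma_k$ equation have a long history. Caffarelli, Nirenberg and Spruck \cite{CNS4} treated star-shaped hypersurfaces with $f=f(X)$, and Guan, Li and Li \cite{GLL} treated the curvature measure problem. For general $f(X,\nu)$, Guan, Ren and Wang \cite{GRW} settled the case $k=2$ and the convex case, and Ren and Wang \cite{RW1,RW2} settled $k=n-1,n-2$. Lu \cite{Lu} proved the estimate in $\mathbb{H}^{n+1}$ for every $k$, under the hypothesis that $M$ is semi-convex, that is, $\kappa_i\geq -K$. Estimates without this hypothesis were recently obtained in $\R^{n+1}$ for $k\geq n/2$ by Yan \cite{Yan}, see also Yang \cite{Yang}, and for the Hessian equation with arbitrary $k$ by Ren, Wang and Yin \cite{RWY}. All of these results require either a closed hypersurface or a second derivative bound on the boundary.

The interior theory is quite different. For $k=2$, interior Hessian estimates were proved for semi-convex solutions by Shankar and Yuan \cite{SY} and for all admissible solutions by Li and Wu \cite{LW}; see also \cite{HLT}, and \cite{QY} for the curvature equation. For $k\geq3$ no such estimate exists, by the examples of Pogorelov \cite{Pog} and Urbas \cite{Urbas}. Solutions with constant right hand side may even fail to be $C^1$ \cite{CY}. Thus the interior gradient estimates of Korevaar \cite{Kor87}, Trudinger \cite{Tru} and Chou and Wang \cite{CW}, recently refined by Liu, Ma and Zang \cite{LMZ}, cannot be improved to a modulus of continuity for the gradient.

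\medskip

The singularities in these examples are modelled on convex functions. It is natural to ask whether this is forced, and how much of the semi-convexity assumed in \cite{Lu,SY} follows from the equation itself. We show that a H\"older form of semi-convexity always holds.

Define the \emph{order} of $\Gamma$ to be the least integer $k$ such that $\Gamma$ contains the vector with $k$ entries equal to $1$ and the others equal to $0$. The order of $\Gamma_k$ is $k$. Our main result is the following.

\begin{theo}\label{Theorem-Curvature}
Let $\Gamma$ have order $k$. There exists $\alpha=\alpha(n,\Gamma)\in(0,1)$ with the following property. Let $M$ be the graph of a function $u\in C^2(B_1)$ in a coordinate chart of a Riemannian manifold, with $\nu$ pointing downwards, and let $M$ satisfy (\ref{Equation}).
\begin{enumerate}
\item For all points $X,Y\in M$ lying over $B_{1/2}$,
\begin{align}\label{Main}
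\langle Y-X,\nu(X)\rangle\leq C|Y-X|^{1+\alpha}.
\end{align}
\item For every ball $B_r(x)\subset B_{1/2}$, the set $Du(B_r(x))$ lies within distance $Cr^{\frac{\alpha}{1+\alpha}}$ of an affine subspace of dimension $k-1$.
\end{enumerate}
The constant $C$ depends only on $n,\Gamma,\sup|Du|,\sup f$ and the ellipticity and $C^1$ norm of the ambient metric in the chart.
\end{theo}

Here $Y-X$ is the difference of coordinates. Semi-convexity in the sense of \cite{Lu} is inequality (\ref{Main}) with $\alpha=1$. The theorem applies in particular to every strictly star-shaped hypersurface in $\mathbb{H}^{n+1}$ with $\kappa\in\Gamma_k$ and bounded $\sigma_k(\kappa)$. It needs no boundary condition, no continuity of $f$ and no positive lower bound for $f$. For $k=1$, part (2) is the classical H\"older estimate for the gradient. For $3\leq k\leq n-1$, we are not aware of an earlier purely interior pointwise estimate beyond the Lipschitz bound.

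We prove the theorem for viscosity solutions, so it describes the singularities which do occur.

\begin{coro}\label{Corollary}
Let the graph of a Lipschitz function $u$ be a viscosity solution of (\ref{Equation}) with $f$ bounded. At every interior point $x$, the functions $r^{-1}(u(x+r\,\cdot)-u(x))$ converge as $r\to0$. The limit is the sum of a linear function and a convex function of $k-1$ variables. The gradient $Du$ is continuous on the set where it exists, and the complement of this set is countably $\mathcal{H}^{n-1}$-rectifiable.
\end{coro}

The same conclusions hold for the Lipschitz solutions of the $\sigma_k$ Loewner-Nirenberg problem found in \cite{GLN}, which need not be differentiable \cite{LN}; see Remark \ref{Remark-Yamabe}.

For Hessian equations no gradient bound has to be assumed. Denote by $\partial u(x)$ the convex hull of all limits of $Du(x_j)$ with $x_j\to x$.

\begin{theo}\label{Theorem-Hessian}
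Let $\Gamma$, $k$ and $\alpha$ be as in Theorem \ref{Theorem-Curvature}. Let $u\in C(B_1)$ satisfy $\lambda(D^2u)\in\overline\Gamma$ and $F(\lambda(D^2u))\leq\Lambda$ in the viscosity sense. Then $u$ is Lipschitz in $B_{1/2}$, and for $x,y\in B_{1/2}$ and $p\in\partial u(x)$,
\begin{align}\label{Main-Hessian}
u(y)\geq u(x)+p\cdot(y-x)-C(n,\Gamma)\Big(\osc_{B_1}u+\Lambda\Big)|y-x|^{1+\alpha}.
\end{align}
Every viscosity solution of $\lambda(D^2u)\in\partial\Gamma$ in $\R^n$ with $u=o(|x|^{1+\alpha})$ at infinity is the sum of a linear function and a convex function of $k-1$ variables.
\end{theo}

Every convex function of $k-1$ variables solves $\lambda(D^2u)\in\partial\Gamma$. So for $k\geq2$ there is no two-sided estimate, and the number $k-1$ cannot be lowered. The H\"older form of the estimate is also optimal for the class of equations considered.

\begin{theo}\label{Theorem-Example}
For every $\alpha>0$ there are $n,\Gamma,F$ as above and a continuous viscosity solution of $F(\lambda(D^2u))=1$ in $B_1\subset\R^n$ for which (\ref{Main-Hessian}) fails with every constant.
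\end{theo}

Our exponent is obtained by compactness and is not explicit. The cone in Theorem \ref{Theorem-Example} is not a G\aa rding cone, and we do not decide whether $\alpha=1$ is possible for $\sigma_k$ with smooth data.

\medskip

The proof is a blow-up argument in the style of Simon \cite{Simon}. The difficulty is that we can only normalize the failure of convexity, while the convex part of the solution may be arbitrarily larger. Blow-up limits can therefore take the value $+\infty$, and their domains can collapse to a lower dimension. We show that such a limit still solves an equation of the same type. This uses the idea of Kiselman's minimum principle \cite{Kis}, see also \cite{RWN}. We then prove that entire solutions which are convex up to a linear error are convex. For this we compare the solution with its translates and its homothetic copies. The comparison belongs to the family of two and three point maximum principles of Ishii and Lions \cite{IL} and Korevaar \cite{Kor83}, used recently for Hessian equations in \cite{HLT,LMZ}. It rests on the fact that the equation is uniformly elliptic in directions where the solution is concave. This fact underlies the gradient estimates in \cite{Kor87,Tru,CW,LMZ}, and we need a form of it for arbitrary cones. Liouville theorems for \emph{bounded} solutions of degenerate Hessian equations were proved by Fang, Ma and Wu \cite{FMW}, also by induction on the dimension.

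\medskip

Section 2 contains preliminaries on cones and approximately convex functions. Section 3 contains an inequality for the cone and two barrier lemmas. Limits of solutions are studied in Section 4, and the Liouville theorem is proved in Section 5. Theorem \ref{Theorem-Curvature} and Corollary \ref{Corollary} are proved in Section 6, and Theorems \ref{Theorem-Hessian} and \ref{Theorem-Example} in Section 7.

\section{Preliminaries}

We identify symmetric matrices with quadratic forms and write $A(\xi)=A(\xi,\xi)$. For a positive definite form $g$, let $\Gamma(g)$ be the set of forms whose eigenvalues with respect to $g$ lie in $\Gamma$. We write $\Gamma$ for $\Gamma(I)$. The set $\Gamma(g)$ is an open convex cone containing all positive definite forms \cite{CNS3}. Hence $\overline\Gamma(g)+\Gamma(g)\subset\Gamma(g)$, and both $\Gamma(g)$ and $\overline\Gamma(g)$ are preserved by adding a nonnegative form.

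Let $\one_i\in\R^n$ have its first $i$ entries equal to $1$ and the others equal to $0$. Throughout, $k$ is the order of $\Gamma$, and $\vartheta\in(0,1)$ is fixed so that $\one_k-\vartheta\one_n\in\Gamma$. For $1\leq d\leq n$, set
\begin{align*}
\Gamma^{(d)}=\{\mu\in\R^d:(\mu,t,\cdots,t)\in\Gamma\text{ for some }t\}.
\end{align*}
This is either $\R^d$ or a cone of the same kind as $\Gamma$, and $(\Gamma^{(d)})^{(d')}=\Gamma^{(d')}$.

\begin{lemm}\label{Cone-Lemma}\
\begin{enumerate}
\item If $\lambda\in\overline\Gamma$ has a negative entry, it has at least $k$ positive entries.
\item A nonnegative form of rank $k$ belongs to $\Gamma(g)$ for every $g$.
\item If $A\in\overline\Gamma(g)$ and $H$ is a subspace of dimension $d$, then $A|_H\in\overline{\Gamma^{(d)}}(g|_H)$.
\end{enumerate}
\end{lemm}

\begin{proof}
If (1) fails, then $t\one_{k-1}-(0,\cdots,0,\epsilon)\in\overline\Gamma$ for some $t,\epsilon>0$. Average over the permutations of the last $n-k+1$ entries and add $\frac{\epsilon}{n-k+1}\one_n$. This gives $\one_{k-1}\in\Gamma$, a contradiction. In (2), the eigenvalues dominate a positive multiple of $\one_k$. For (3), take $g=I$ and note that $A\leq(A|_H+\epsilon I)\oplus tI$ for every $\epsilon>0$ and large $t$.
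\end{proof}

We treat curvature and Hessian equations together. Let $G(x)$ be a family of quadratic forms on $\R^n\times\R$ such that, for some $L$,
\begin{align}\label{Structure}
L^{-1}|\xi|^2\leq G(x)(\xi,t)\leq L(|\xi|^2+t^2),\quad |G(x)-G(y)|\leq L|x-y|.
\end{align}
For $p\in\R^n$, let $g_{x,p}(\xi)=G(x)(\xi,p\cdot\xi)$. This is the metric induced on a graph with slope $p$. Hessian equations correspond to $G_0(\xi,t)=|\xi|^2$.

Let $u$ be a lower semi-continuous function on an open set, with values in $(-\infty,+\infty]$. Assume that $\dom u=\{u<+\infty\}$ has nonempty interior and that $u$ is continuous there. We call $u$ a \emph{$(G,\Lambda)$-solution} if the following hold for $\varphi\in C^2$.
\begin{itemize}
\item[(a)] If $\varphi$ touches $u$ from above at $x\in\intr\dom u$, then
\begin{align*}
D^2\varphi(x)+\Lambda I\in\overline\Gamma(g_{x,D\varphi(x)}).
\end{align*}
\item[(b)] If $\varphi$ touches $u$ from below at $x\in\dom u$, then
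\begin{align*}
D^2\varphi(x)-\Lambda I\notin\Gamma(g_{x,D\varphi(x)}).
\end{align*}
\end{itemize}
An \emph{entire solution} is a $(G_0,0)$-solution on $\R^n$. This class is invariant under translations, dilations, multiplication by positive constants and addition of affine functions.

We use two standard facts about viscosity solutions. The first is the theorem of sums \cite[Theorem 3.2]{CIL}. Suppose that $u(x+\xi)-v(x)-\Psi(x,\xi)$ has a local maximum, where $u$ and $-v$ are upper semi-continuous and $\Psi\in C^2$. Then for every $\epsilon'>0$ there are a limiting superjet $(D_\xi\Psi,A)$ of $u$ at $x+\xi$ and a limiting subjet $(D_\xi\Psi-D_x\Psi,B)$ of $v$ at $x$ such that
\begin{align}\label{Sums}
A(\eta+\zeta)-B(\eta)\leq D^2\Psi\big((\eta,\zeta)\big)+\epsilon'(|\eta|^2+|\zeta|^2)\quad\text{for all }\eta,\zeta.
\end{align}
Conditions (a) and (b) are closed, so they hold for limiting jets. If $u$ is continuous near $x+\xi$, we may allow $v$ to take the value $+\infty$, by truncating it at the level $v(x)+1$.

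The second fact concerns a closed convex cone $\mathcal{K}$ of forms containing the nonnegative ones. If a continuous function satisfies $D^2w\in\mathcal{K}$ in the sense of test functions from above, then its mollifications satisfy it classically. Indeed, the condition is a family of linear inequalities with constant coefficients, for which viscosity and distributional subsolutions agree \cite{Ishii}.

\medskip

For $x,y\in\dom u$ and $t\in[0,1]$, define the convexity defect
\begin{align*}
E_u(x,y;t)=u((1-t)x+ty)-(1-t)u(x)-tu(y).
\end{align*}
Let $\omega$ be continuous and nondecreasing with $\omega(0)=0$. A lower semi-continuous function $u$ on a ball or on $\R^n$ is called \emph{$\omega$-convex} if $E_u(x,y;t)\leq\omega(|x-y|)$ for all $x,y,t$. Then $\dom u$ is convex. When $\omega(r)=r$ we say that $u$ is $r$-convex. Part (2) below is due to Hyers and Ulam \cite{HU}.

\begin{lemm}\label{Approx-Lemma}
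Let $u$ be $\omega$-convex, let $x,y\in\dom u$ and put $r=|x-y|$.
\begin{enumerate}
\item For $0<t\leq s\leq1$, we have $E_u(x,y;t)\leq\frac{t}{s}E_u(x,y;s)+\omega(sr)$. Hence $E_u(x,y;t)\leq\sqrt{t}\,\omega(r)+\omega(\sqrt{t}\,r)$, and $u((1-t)x+ty)\to u(x)$ as $t\to0$.
\item On a compact convex set of diameter $\rho$, the function $u$ exceeds its convex envelope by at most $n\omega(\rho)$.
\item $u$ is continuous on the relative interior of $\dom u$. A uniformly bounded family of $\omega$-convex functions is locally equicontinuous.
\end{enumerate}
\end{lemm}

\begin{proof}
For (1), use $\omega$-convexity on the segment from $x$ to $(1-s)x+sy$, then take $s=\sqrt t$ and use lower semi-continuity. For (2), Carath\'eodory's theorem reduces the claim to convex combinations of $n+1$ points, and we apply the definition $n$ times. By (2), $u$ is locally bounded on the relative interior of its domain. Part (1), applied to segments of fixed length, then gives a modulus of continuity.
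\end{proof}

Suppose that $\dom u$ has an interior point, and move $x,y$ slightly towards it. By part (1) and lower semi-continuity, this changes $u(x),u(y)$ arbitrarily little and decreases $E_u(x,y;t)$ arbitrarily little. So we may always assume that the endpoints of a segment are interior points.

Recall that $u_j$ \emph{epi-converges} to $u$ if $\liminf u_j(x_j)\geq u(x)$ whenever $x_j\to x$, and every $x$ is the limit of a sequence with $u_j(x_j)\to u(x)$. Every sequence has an epi-convergent subsequence, and the limit is lower semi-continuous \cite[Chapter 7]{RoW}. A strict local minimum point of $u-\varphi$ is a limit of local minimum points of $u_j-\varphi$. Suppose that the $u_j$ are $\omega$-convex and locally uniformly bounded below. Then $u$ is $\omega$-convex, and by Lemma \ref{Approx-Lemma} the convergence is locally uniform in $\intr\dom u$.

The next lemma keeps a convexity defect from disappearing in the limit.

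\begin{lemm}\label{Tilt-Lemma}
Let $u_j$ be $\omega$-convex on $B_{R_j}$, where $R_j\to\infty$. Let $x_j,y_j\in\intr\dom u_j$ be bounded, and suppose that $E_{u_j}(x_j,y_j;t_j)\geq\delta>0$. Then there are affine functions $\ell_j$ with the following properties.
\begin{enumerate}
\item The functions $u_j-\ell_j$ are locally uniformly bounded below, and all their epi-limits are non-convex.
\item If $u_j$ is locally uniformly bounded below and $u_j(x_j),u_j(y_j)\leq C$, then (1) also holds for $u_j-(1-\mu)\ell_j$, for small fixed $\mu>0$.
\item If $u_j$ is Lipschitz, then $|D\ell_j|\leq\operatorname{Lip}u_j+C(n,\omega,\delta)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Put $z_j=(1-t_j)x_j+t_jy_j$ and fix $\rho>0$ with $n\omega(2\rho)\leq\delta/4$. Let $\ell_j$ support at $z_j$ the convex envelope of $u_j$ on $\overline B_\rho(z_j)$, and put $v_j=u_j-\ell_j$. Then
\begin{align*}
v_j\geq0\text{ on }\overline B_\rho(z_j),\quad v_j(z_j)\leq\frac\delta4,\quad (1-t_j)v_j(x_j)+t_jv_j(y_j)\leq-\frac{3\delta}4.
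\end{align*}
The first two inequalities give (3). If $r=|x-z_j|\geq\rho$, then $\omega$-convexity on the segment from $z_j$ to $x$ gives $v_j(x)\geq-\frac r\rho(\frac\delta4+\omega(r))$.

Let $w_j=v_j$ in case (1), and $w_j=\mu u_j+(1-\mu)v_j$ in case (2). In both cases $w_j$ is locally uniformly bounded below, and
\begin{align*}
w_j\geq-\frac\delta8\text{ on }\overline B_\rho(z_j),\quad (1-t_j)w_j(x_j)+t_jw_j(y_j)\leq-\frac\delta2.
\end{align*}
If $t_j\to0$ along a subsequence, then $x_j-z_j\to0$ and these inequalities contradict each other. The same is true if $t_j\to1$. Thus, for an epi-limit $w$ and limits $x,y,z,t$, we have $t\in(0,1)$ and $(1-t)w(x)+tw(y)\leq-\delta/2<w(z)$.
\end{proof}

\section{A cone inequality and two barrier lemmas}

The following inequality is the only place where ellipticity enters quantitatively. It says that maximizing an admissible form along a concave direction moves it a definite distance into the cone.

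\begin{lemm}\label{Key-Lemma}
Let $A\in\overline\Gamma$, let $A(e)=-\beta<0$ for some vector $e$, and let $\gamma\geq0$. Define the quadratic form
\begin{align*}
A_\gamma(\eta)=\max_{s\in\R}\big(A(\eta+se)-\gamma s^2\big).
\end{align*}
Then
\begin{align*}
A_\gamma-\frac{\vartheta}{k}\frac{\beta^2}{(\beta+\gamma)|e|^2}I\in\overline\Gamma.
\end{align*}
\end{lemm}

\begin{proof}
We may assume $|e|=1$. We have
\begin{align*}
A_\gamma=A+\frac{Ae\otimes Ae}{\beta+\gamma}=\frac{\gamma}{\beta+\gamma}A+\frac{\beta}{\beta+\gamma}A_0.
\end{align*}
By convexity and homogeneity of $\Gamma$, it is enough to treat $\gamma=0$ and $\beta=1$.

Let $A'$ be the restriction of $A$ to $e^\perp$, with eigenvalues $\mu_1\geq\cdots\geq\mu_{n-1}$. The form $A_0$ has $e$ in its kernel and dominates $A'$ on $e^\perp$. Hence $A_0\geq A'\oplus0$.

Averaging $A$ with its reflection in $e^\perp$ shows that $\lambda=(\mu,-1)\in\overline\Gamma$. By Lemma \ref{Cone-Lemma}, $\mu_1,\cdots,\mu_k>0$. Let $\lambda^{(i)}$ be obtained from $\lambda$ by exchanging the $i$-th and $n$-th entries. Then
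\begin{align*}
(\mu,0)-\frac1k\one_k=\lambda+\sum_{i=1}^k\frac{\lambda^{(i)}-\lambda}{k(1+\mu_i)}
\end{align*}
is a convex combination of elements of $\overline\Gamma$. Adding $\frac1k(\one_k-\vartheta\one_n)\in\Gamma$, we obtain $(\mu,0)-\frac\vartheta k\one_n\in\Gamma$.
\end{proof}

In the rest of this section, $u$ is an $r$-convex entire solution. We estimate $E_u(x_0,y;t)$ for small $t$, where $x_0\in\dom u$ and $y\in\intr\dom u$. After a translation and a rescaling $u(R\,\cdot)/R$, we may assume $x_0=0$ and $|y|=1$. Let $B=\overline B_{1/2}$. For $x\in B\cap\dom u$ and $0<\tau\leq1$, set $z=\frac{x+\tau y}{1+\tau}$ and
\begin{align*}
W(x,\tau)=(1+\tau)u(z)-u(x)-\tau u(y)=(1+\tau)E_u\Big(x,y;\frac{\tau}{1+\tau}\Big).
\end{align*}
Then $W\leq3$. By Lemma \ref{Approx-Lemma}, $\limsup_{\tau\to0}W\leq0$ uniformly in $x$.

We will compare $W$ on $B\times(0,\tau_0]$ with lower semi-continuous barriers $\Psi\geq0$ such that $\Psi_{\tau\tau}=-2N$, and $W\leq\Psi$ where $|x|=\frac12$ or $\tau=\tau_0$. Suppose that $\sup(W-\Psi)>0$. The supremum is approached only with $\tau$ bounded away from zero, and then $z$ stays in a compact subset of $\intr\dom u$. So we may replace $u(z)$ by $w(z)$, where $w$ is a close mollification of $u$ and $D^2w\in\overline\Gamma$. Writing $\mathcal{W}(x,\tau)=(1+\tau)w(z)$, we find that
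\begin{align*}
\mathcal{W}(x,\tau)-u(x)-\tau u(y)-\Psi(x,\tau)
\end{align*}
attains a maximum at some $(\bar x,\bar\tau)$ with $|\bar x|<\frac12$ and $0<\bar\tau<\tau_0$. At this point,
\begin{align*}
\beta:=-\mathcal{W}_{\tau\tau}\geq2N.
\end{align*}

Suppose moreover that $\mathcal{W}-cu(x)-\delta|x|^2-q(\tau)$ has a local maximum at $(\bar x,\bar\tau)$, where $c,\delta>0$, $q''\leq\gamma$ and $\gamma\geq0$. We claim that
\begin{align}\label{Touch}
\beta^2\leq C_0\delta(\beta+\gamma),\quad\text{where }C_0=5k/\vartheta.
\end{align}
Indeed, put $A=D^2w(z)/(1+\bar\tau)$ and $e=y-z$, so that $|e|\leq\frac32$. A direct computation gives $D^2\mathcal{W}((\eta,s))=A(\eta+se)$. In particular $A(e)=-\beta$. Let $s(\eta)$ be the linear function which attains the maximum defining $A_\gamma(\eta)$, and substitute $\tau=\bar\tau+s(x-\bar x)$. This produces a smooth function which touches $cu$ from below at $\bar x$ and has Hessian at least $A_\gamma-2\delta I$. By (b), $A_\gamma-2\delta I\notin\Gamma$. Now Lemma \ref{Key-Lemma} gives (\ref{Touch}).

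\begin{lemm}\label{Linear-Lemma}
There is $C_1=C_1(\Gamma)$ such that $E_u(x,y;t)\leq C_1t|x-y|$ for all $x,y\in\dom u$ and $t\in[0,1]$.
\end{lemm}

\begin{proof}
Take $\tau_0=1$, $N=7C_0$ and $\Psi=12|x|^2+N\tau(2-\tau)$. The boundary inequalities hold because $W\leq3$. If $\sup(W-\Psi)>0$, then (\ref{Touch}) with $\delta=12$ and $\gamma=0$ gives $2N\leq12C_0$, which is false. So $W(0,\tau)\leq2N\tau$. This is the claim for $t\leq\frac12$. For $t\geq\frac12$ it follows from $r$-convexity.
\end{proof}

The second lemma makes the constant small when $u$ is almost convex on a large sublevel set. Nothing more is assumed where $u$ is very large.

\begin{lemm}\label{Small-Lemma}
There is $C_2=C_2(\Gamma)$ with the following property. Let $\epsilon\in(0,1)$ and $K>0$. In the normalization above, suppose that $u\geq u(0)-K$ on $B$, and that $E_u(x,y;t)\leq\epsilon^2/2$ for all $t$ and all $x\in B$ with $u(x)\leq u(0)+K/\epsilon^2$. Then
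\begin{align*}
E_u(0,y;t)\leq C_2\epsilon t\quad\text{for }0\leq t\leq\epsilon/2.
\end{align*}
\end{lemm}

\begin{proof}
By Lemma \ref{Linear-Lemma}, $W\leq b\tau$ with $b=\frac32C_1$. Put
\begin{align*}
S(x)=\frac{\epsilon^2}{K}\big(u(x)-u(0)\big)+|x|^2+2\epsilon^2,
\end{align*}
so that $S\geq|x|^2+\epsilon^2$ on $B$. Take $\tau_0=\epsilon$, $N\geq1$ and
\begin{align*}
\Psi=2b\tau\sqrt{S(x)}+N\tau(2\epsilon-\tau).
\end{align*}
Where $|x|=\frac12$, we have $\Psi\geq b\tau\geq W$. Where $\tau=\epsilon$, either $W\leq\epsilon^2\leq\Psi$ by hypothesis, or $S\geq1$ and $W\leq b\tau\leq\Psi$.

Suppose that $\sup(W-\Psi)>0$, and let $(\bar x,\bar\tau)$ be as above. Put $\delta=b\bar\tau/\sqrt{S(\bar x)}$, so that $\delta\leq b$. We have
\begin{align*}
2b\tau\sqrt{S(x)}\leq\delta S(x)+\frac{b^2\tau^2}{\delta},
\end{align*}
with equality at $(\bar x,\bar\tau)$. Hence (\ref{Touch}) applies with $c=1+\delta\epsilon^2/K$ and $\gamma=2b^2/\delta$, and gives
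\begin{align*}
\beta^2\leq C_0b\beta+2C_0b^2.
\end{align*}
Since $\beta\geq2N$, this is false for a large $N$ depending only on $\Gamma$. Thus $W(0,\tau)\leq\Psi(0,\tau)\leq(3b+2N)\epsilon\tau$ for $\tau\leq\epsilon$.
\end{proof}

\section{Limits of solutions}

We now show that the equation survives when the domain of a limit collapses.

\begin{lemm}\label{Limit-Lemma}
Let $u_j$ be $\omega$-convex $(G_j,\Lambda_j)$-solutions on $B_{R_j}$, where $R_j\to\infty$, $\Lambda_j\to0$ and $G_j\to G_0$ locally uniformly. Suppose that the $u_j$ are locally uniformly bounded below and epi-converge to $u$. Let $H$ be the affine hull of $\dom u$, and suppose that $d=\dim H\geq1$. Then $\Gamma^{(d)}\neq\R^d$, and $u|_H$ is an $\omega$-convex entire solution for the cone $\Gamma^{(d)}$.
\end{lemm}

\begin{proof}
We may assume that $H$ is a linear subspace. Suppose that $\varphi$ touches $u|_H$ from below at $x_0$ and that $D^2\varphi(x_0)\in\Gamma^{(d)}$. Write $x=(x',x'')\in H\times H^\perp$. For large $t$, the function $\varphi(x')+t|x''|^2-|x-x_0|^4$ touches $u$ strictly from below at $x_0$ and has Hessian in $\Gamma$ there. This contradicts (b) for $u_j$ when $j$ is large. So $u|_H$ satisfies (b). Since $u|_H$ can be touched from below somewhere, $\Gamma^{(d)}\neq\R^d$.

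It remains to prove (a) near a relative interior point $x_0$ of $\dom u$. Choose a closed ball $B\subset\R^n$ centred at $x_0$ such that $B\cap H$ lies in the relative interior of $\dom u$. Fix $m>\max_{B\cap H}u$, and let $Z_j$ be the convex hull of $\{x\in B:u_j(x)\leq m\}$. By Lemma \ref{Approx-Lemma}, the $u_j$ are uniformly bounded on $Z_j$, and $Z_j$ has nonempty interior for large $j$. By epi-convergence, $Z_j\to B\cap H$ in the Hausdorff distance.

By John's theorem, $Z_j=c_j+T_jK_j$, where $T_j$ is linear and invertible and $K_j$ is convex with $B_1\subset K_j\subset\overline B_n$. Along a subsequence, $c_j\to c$, $T_j\to T$ and $K_j\to K$. Then $c+TK=B\cap H$, so $T$ maps onto $H$. Put $U_j(\zeta)=u_j(c_j+T_j\zeta)$. Then
\begin{align}\label{Limit-1}
E_{U_j}(\zeta,\zeta';t)\leq\omega(|T_j(\zeta-\zeta')|).
\end{align}
Hence a subsequence converges locally uniformly in $\intr K$ to a bounded continuous function $U$. By (\ref{Limit-1}), $U$ is convex on each fibre
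\begin{align*}
K_x=\{\zeta\in\intr K:c+T\zeta=x\},\quad x\in H\cap\intr B.
\end{align*}
These fibres are nonempty.

\medskip

{\bf Step 1:} $u(x)=\inf_{K_x}U$.

The inequality $u(x)\leq\inf_{K_x}U$ follows from epi-convergence. Conversely, choose $x_j\to x$ with $u_j(x_j)\to u(x)$. Write $x_j=c_j+T_j\zeta_j$, where $\zeta_j\in K_j$, and assume $\zeta_j\to\zeta$. Take $\zeta'\in K_x$ and $t\in(0,1)$. Then $(1-t)\zeta+t\zeta'\in K_x$, and $T_j(\zeta_j-\zeta')\to0$. So (\ref{Limit-1}) gives
\begin{align*}
U((1-t)\zeta+t\zeta')\leq(1-t)u(x)+tU(\zeta').
\end{align*}
Now let $t\to0$.

\medskip

{\bf Step 2:} Let $\mathcal{K}$ be the set of forms $A$ on $\R^n$ such that $A(S\,\cdot)\in\overline{\Gamma^{(d)}}$ for every linear map $S:H\to\R^n$ with $TS=\mathrm{id}_H$. Then $D^2U\in\mathcal{K}$ in the sense of test functions from above.

Let $\varphi$ touch $U$ strictly from above. Up to constants, it touches $U_j$ from above at nearby points $\zeta_j$. Apply (a) for $u_j$, restrict to the subspace $T_jS(H)$, and parametrize this subspace by $\xi\in H$. By Lemma \ref{Cone-Lemma}, the form
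\begin{align*}
D^2\varphi(\zeta_j)(S\xi)+\Lambda_j|T_jS\xi|^2
\end{align*}
has eigenvalues in $\overline{\Gamma^{(d)}}$ with respect to the metric
\begin{align*}
G_j(c_j+T_j\zeta_j)\big(T_jS\xi,\ D\varphi(\zeta_j)\cdot S\xi\big).
\end{align*}
Only the bounded tangential part of the gradient appears here, so this metric converges to $|\xi|^2$. The claim follows.

\medskip

{\bf Step 3:} Let $\chi$ be a mollifier supported in $B_{1/2}$. Let $b\geq0$ be a smooth function on $\intr K$ with $D^2b>0$ which tends to $+\infty$ at $\partial K$. Set
\begin{align*}
U^\epsilon(\zeta)=\int U((1-\epsilon)\zeta+\epsilon\zeta')\chi(\zeta')\,d\zeta'+\epsilon b(\zeta),\quad u^\epsilon(x)=\min_{K_x}U^\epsilon.
\end{align*}
The set $\mathcal{K}$ is a closed convex cone containing the nonnegative forms, so $D^2U^\epsilon\in\mathcal{K}$. Along the fibres, $U^\epsilon$ has positive definite Hessian and tends to $+\infty$ at the boundary. Hence the minimum is attained at a unique point $\zeta(x)$, which depends smoothly on $x$.

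Differentiating $c+T\zeta(x)=x$ shows that $S=D\zeta(x)$ satisfies $TS=\mathrm{id}_H$. It also shows that $D^2\zeta$ takes values in $\ker T$, on which $DU^\epsilon(\zeta(x))$ vanishes. Therefore
\begin{align*}
D^2u^\epsilon=D^2U^\epsilon(S\,\cdot)\in\overline{\Gamma^{(d)}}.
\end{align*}

By Step 1 and the continuity of $u$, we have $u^\epsilon\geq u-o(1)$ locally uniformly. For the reverse inequality near a point $x_1$, choose $\zeta_1\in K_{x_1}$ with $U(\zeta_1)$ close to $u(x_1)$, fix $S$, and use $u^\epsilon(x)\leq U^\epsilon(\zeta_1+S(x-x_1))$. Thus $u^\epsilon\to u$ locally uniformly near $x_0$, and $u|_H$ satisfies (a).
\end{proof}

\section{A Liouville theorem}

The following theorem determines the exponent $\alpha$.

\begin{theo}\label{Theorem-Liouville}
There exists $\alpha=\alpha(n,\Gamma)\in(0,1)$ with the following property. Let $1\leq d\leq n$ and $\Gamma^{(d)}\neq\R^d$. If an entire solution for $\Gamma^{(d)}$ is $Kr(1+r)^\alpha$-convex for some constant $K$, then it is convex.
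\end{theo}

We first treat the case $\alpha=0$, together with a version for graphs.

\begin{prop}\label{Prop-Linear}
Suppose that either
\begin{itemize}
\item[(I)] $u$ is an $r$-convex entire solution, or
\item[(II)] $u$ is a Lipschitz $(G,0)$-solution on $\R^n$, with $G$ independent of $x$.
\end{itemize}
Then $u$ is the sum of a linear function and a convex function of $k-1$ variables.
\end{prop}

\begin{proof}
We argue by induction on $n$, for all cones at once. By Lemma \ref{Linear-Lemma} in (I), and trivially in (II),
\begin{align}\label{Liouville-1}
E_u(x,y;t)\leq Ct|x-y|.
\end{align}
We may assume that $0\in\intr\dom u$ and $u(0)=0$. Since $u$ is bounded near $0$, (\ref{Liouville-1}) with $x=0$ gives $u(y)\geq-C(1+|y|)$.

Choose $R_j\to\infty$ such that $u_j=u(R_j\,\cdot)/R_j$ epi-converges to a function $\bar u$. Then $\bar u\geq-C|x|$, $\bar u(0)=0$, and $\bar u$ satisfies (b). Define
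\begin{align*}
h(\xi)=\sup\Big\{\frac{u(x+t\xi)-u(x)}{t}:x\in\dom u,\ t>0\Big\}.
\end{align*}
The function $h$ is lower semi-continuous, positively homogeneous and subadditive, and $h\geq\bar u$. So it is the support function of a nonempty closed convex set $Q$. Our main task is to prove
\begin{align}\label{Liouville-2}
\bar u=h.
\end{align}

Let $0\neq\xi\in\dom\bar u$. Choose $y_j\in\intr\dom u_j$ with $y_j\to\xi$ and $u_j(y_j)\to\bar u(\xi)$. For $x\in\dom u$ and $t>0$, put $x_j=x/R_j$. Then
\begin{align*}
u(x+t(y_j-x_j))-u(x)=t\big(u_j(y_j)-u_j(x_j)\big)+R_jE_{u_j}(x_j,y_j;t/R_j).
\end{align*}
By lower semi-continuity,
\begin{align}\label{Liouville-3}
\frac{u(x+t\xi)-u(x)}{t}\leq\bar u(\xi)+\limsup_{j\to\infty}\frac{R_j}{t}E_{u_j}(x_j,y_j;t/R_j).
\end{align}
Together with (\ref{Liouville-1}), this gives $h\leq\bar u+C|\xi|$. So $\bar u$ and $h$ have the same domain, a convex cone which we denote by $D$.

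\medskip

{\bf Case 1:} $D$ has empty interior. This can only happen in (I).

We claim that for every fixed $m$,
\begin{align}\label{Liouville-4}
\sup\{E_{u_j}(x,y;t):x,y\in B_m,\ u_j(x)\leq m,\ u_j(y)\leq m,\ t\in[0,1]\}\to0.
\end{align}
Otherwise Lemma \ref{Tilt-Lemma}(2) applies along a subsequence, and gives a non-convex epi-limit $v$ of
\begin{align*}
u_j-(1-\mu)\ell_j=\mu u_j+(1-\mu)(u_j-\ell_j).
\end{align*}
Since $u_j-\ell_j$ is locally uniformly bounded below, $\dom v\subset D$. So the affine hull of $\dom v$ has dimension $d<n$, and $d\geq1$ because $v$ is not convex. This is already impossible if $n=1$. If $n>1$, then by Lemma \ref{Limit-Lemma} the function $v$ is an $r$-convex entire solution for $\Gamma^{(d)}$ on this hull. This contradicts the induction hypothesis, and (\ref{Liouville-4}) follows.

Fix $\epsilon\in(0,1)$. We apply Lemma \ref{Small-Lemma} to $u_j$ and the points $x_j,y_j$ in (\ref{Liouville-3}), after rescaling by $|y_j-x_j|$, which tends to $|\xi|$. Its first hypothesis holds with $K$ independent of $j$, because $u_j\geq-C(1+|x|)$ and $u_j(x_j)\to0$. Its second hypothesis then holds for large $j$ by (\ref{Liouville-4}). So the last term in (\ref{Liouville-3}) is at most $C_2\epsilon|\xi|$. Letting $\epsilon\to0$, we obtain (\ref{Liouville-2}).

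\medskip

{\bf Case 2:} $D$ has nonempty interior.

By Alexandrov's theorem, $h$ is twice differentiable at almost every unit vector $e\in\intr D$. It is enough to show $\bar u(e)=h(e)$ for such $e$. Indeed, replacing $R_j$ by $tR_j$ gives the same equality at $te$. Continuity gives it on $\intr D$. For any other $\xi\in D$, approach $\xi$ along a segment in $\intr D$, and use Lemma \ref{Approx-Lemma}(1) for $\bar u$ and lower semi-continuity for $h$.

Take $e=e_1$ and write $\xi=(\xi_1,\xi')$. There are $p\in\R^n$, $b>0$ and $\rho\in(0,1)$ such that the function
\begin{align*}
\tilde h(\xi)=p\cdot\xi+b|\xi'|^2/\xi_1
\end{align*}
satisfies $\tilde h(e)=h(e)$, and the cone $\{\xi_1>0,\ |\xi'|\leq\rho\xi_1\}$ lies in $\intr D$, with $\tilde h\geq h+|\xi'|^2/\xi_1$ on it.

Suppose that $\bar u(e)<h(e)$. We have $u_j\to\bar u$ uniformly near $e$, and $u_j\geq-C|x|-C/R_j$. So, after decreasing $\rho$, we have for large $j$
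\begin{align}\label{Liouville-5}
u_j(x+\xi)-u_j(x)\leq\tilde h(\xi)-\rho\quad\text{if }|x|\leq\rho,\ \xi_1=1,\ |\xi'|\leq\rho.
\end{align}
Let $N\geq1$ be a large constant to be chosen, and let $\epsilon=\rho^2N^{-1}\exp(-N)$. Set
\begin{align*}
\phi=\xi_1-\frac{2|x|^2}{\rho^2},\quad \psi=\epsilon\xi_1\big(\exp(N\phi)-\exp(-N)\big).
\end{align*}
Consider the test function
\begin{align*}
Z=u_j(x+\xi)-u_j(x)-\tilde h(\xi)+\psi(x,\xi)
\end{align*}
for $x\in\dom u_j$, on the region
\begin{align*}
\mathcal{R}=\{0<\xi_1\leq1,\ |\xi'|\leq\rho\xi_1,\ \phi\geq-1\}.
\end{align*}
On $\mathcal{R}$ we have $|x|\leq\rho$ and $0\leq\psi\leq\rho^2\xi_1$. By the definition of $h$,
\begin{align*}
Z\leq\psi-|\xi'|^2/\xi_1.
\end{align*}
So $Z\leq0$ where $\phi=-1$ or $|\xi'|=\rho\xi_1$, and $\limsup Z\leq0$ as $\xi_1\to0$. By (\ref{Liouville-5}), $Z\leq0$ where $\xi_1=1$.

We claim that $Z\leq0$ on $\mathcal{R}$. Since $\dom u_j+D\subset\dom u_j$, the point $x+\xi$ lies in $\intr\dom u_j$ whenever $x\in\overline{\dom u_j}$. So $Z$ is upper semi-continuous, and if the claim fails it has an interior maximum point $(x,\xi)$. At this point put $a=\epsilon\exp(N\phi)$, so that $aN\leq1$. Below, $c$ and $C$ are positive constants independent of $N$ and $j$.

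Apply (\ref{Sums}) with $\Psi=\tilde h-\psi$ and very small $\epsilon'$. We obtain $A\in\overline\Gamma(g)$ and $B\notin\Gamma(g')$, where $g$ and $g'$ are the metrics of two slopes which differ by $D_x\psi$. Note that $|D_x\psi|\leq CaN\xi_1$. In (I), $g=g'=I$. In (II), both slopes are bounded by the Lipschitz constant of $u$. In both situations there is a matrix $P$ with
\begin{align*}
g(\eta+P\eta)=g'(\eta)\text{ for all }\eta,\quad |P|\leq CaN\xi_1.
\end{align*}

With $\dot\phi=\zeta_1-4x\cdot\eta/\rho^2$, we compute
\begin{align}\label{Liouville-6}
D^2\psi\big((\eta,\zeta)\big)&=a\Big(2N\zeta_1\dot\phi+N^2\xi_1\dot\phi^2-\frac{4N\xi_1}{\rho^2}|\eta|^2\Big)\\\nonumber
&\geq-\frac{a\zeta_1^2}{\xi_1}-CaN\xi_1|\eta|^2.
\end{align}
Let $\hat e=\xi/\xi_1$. By homogeneity, $\hat e$ lies in the kernel of $D^2\tilde h$, and $|D^2\tilde h|\leq C/\xi_1$. Taking $\eta=0$ and $\zeta=\hat e$ in (\ref{Sums}), and using the first line of (\ref{Liouville-6}), we get
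\begin{align}\label{Liouville-7}
\beta:=-A(\hat e)\geq aN+aN^2\xi_1.
\end{align}
Next take $\zeta=P\eta+s\hat e$ and use the second line of (\ref{Liouville-6}). We have $\zeta_1^2\leq2s^2+2|P\eta|^2$ and $|P\eta|^2/\xi_1\leq CaN\xi_1|\eta|^2$. Hence, for all $\eta$ and $s$,
\begin{align}\label{Liouville-8}
B(\eta)\geq A(\eta+P\eta+s\hat e)-\frac{3a}{\xi_1}s^2-CaN\xi_1|\eta|^2.
\end{align}
With $\gamma=3a/\xi_1$, inequality (\ref{Liouville-7}) gives
\begin{align*}
\frac{\beta^2}{\beta+\gamma}\geq\frac12\min\Big\{\beta,\frac{\beta^2}{\gamma}\Big\}\geq\frac16aN^2\xi_1.
\end{align*}
We maximize (\ref{Liouville-8}) in $s$ and apply Lemma \ref{Key-Lemma} in the metric $g$. Since $I+P$ is an isometry from $g'$ to $g$, this yields
\begin{align*}
B-(cN^2-CN)a\xi_1\,g'\in\overline\Gamma(g').
\end{align*}
For $N$ large, it follows that $B\in\Gamma(g')$. This contradiction proves the claim.

Now fix $x\in\dom u$ and $t>0$, evaluate $Z\leq0$ at $(x/R_j,te/R_j)$, multiply by $R_j/t$, and let $j\to\infty$. We obtain
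\begin{align*}
\frac{u(x+te)-u(x)}{t}\leq h(e)-\epsilon\big(1-\exp(-N)\big).
\end{align*}
Since $\epsilon$ and $N$ do not depend on $x$ or $t$, this contradicts the definition of $h(e)$. Thus (\ref{Liouville-2}) holds in Case 2 as well.

\medskip

We can now conclude. By (\ref{Liouville-2}), $h$ satisfies (b). Suppose that $Q$ contains a $k$-dimensional disc with centre $p$ and radius $\rho$. Then $h(x)\geq p\cdot x+\rho|\pi x|$, where $\pi$ is the orthogonal projection onto the directions of the disc. So $p\cdot x+|\pi x|^2-\epsilon|x|^2$ touches $h$ from below at the origin. For small $\epsilon>0$, this contradicts (b) by Lemma \ref{Cone-Lemma}(2).

Hence $Q\subset p+Y$ for some $p$ and some subspace $Y$ of dimension $k-1$. Then $h(\xi)=p\cdot\xi$ for $\xi\in Y^\perp$. By the definition of $h$, the function $u-p\cdot x$ is invariant along $Y^\perp$, so it is a function $v$ on $Y$. Let $\varphi$ touch $v$ from above at an interior point of its domain. Then $\varphi+p\cdot x$ is a test function for $u$ whose Hessian has rank at most $k-1$. By (a) and Lemma \ref{Cone-Lemma}(1), $D^2\varphi\geq0$. So $v$ is convex in the interior of its domain, and hence everywhere by Lemma \ref{Approx-Lemma}(1).
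\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem-Liouville}]
Suppose that the theorem fails. Then for some $d$ there are $\alpha_j\to0$ and non-convex entire solutions $u_j$ for $\Gamma^{(d)}$ such that
\begin{align*}
K_j=\sup\frac{E_{u_j}(x,y;t)}{|x-y|(1+|x-y|)^{\alpha_j}}\in(0,\infty).
\end{align*}
Choose a segment with interior endpoints for which the quotient is at least $K_j/2$. Let $r_j$ be its length, $z_j$ the intermediate point and $E_j$ the defect. The function $u_j(z_j+r_j\,\cdot)/E_j$ has defect $1$ on a segment of length $1$ through the origin. It is $2r(1+r)^{\alpha_j}$-convex, because $1+r_jr\leq(1+r_j)(1+r)$.

By Lemma \ref{Tilt-Lemma}(1) and Lemma \ref{Limit-Lemma}, after subtracting affine functions we obtain a non-convex limit which is an entire solution for some $\Gamma^{(d')}$. This limit is $2r$-convex. After division by $2$, it contradicts Proposition \ref{Prop-Linear}.
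\end{proof}

\section{Curvature equations}

Theorem \ref{Theorem-Curvature} and Corollary \ref{Corollary} will be deduced from a statement about viscosity solutions.

\begin{theo}\label{Theorem-General}
Let $\alpha$ be as in Theorem \ref{Theorem-Liouville}. Let $u$ be an $L$-Lipschitz $(G,L)$-solution in $B_1$, where $G$ satisfies (\ref{Structure}). Then for $x,y\in B_{3/4}$, $t\in[0,1]$ and $p\in\partial u(x)$,
\begin{align}\label{General-1}
E_u(x,y;t)&\leq Ct|x-y|^{1+\alpha},\\\label{General-2}
u(y)&\geq u(x)+p\cdot(y-x)-C|y-x|^{1+\alpha}.
\end{align}
For every ball $B_r(x_0)\subset B_{1/2}$, the set $\partial u(B_r(x_0))$ lies within distance $Cr^{\frac\alpha{1+\alpha}}$ of an affine subspace of dimension $k-1$. Here $C=C(n,\Gamma,L)$.
\end{theo}

\begin{proof}
Let $d(x,y)=\min\{1-|x|,1-|y|\}$. For $s\in(0,1)$, set
\begin{align*}
K=\sup_{x,y\in B_1,\ t\in[0,1]}\frac{d(x,y)^\alpha E_u(x,y;t)}{|x-y|(|x-y|+s)^\alpha}.
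\end{align*}
This is finite, since $E_u\leq L|x-y|$. We claim that $K\leq C(n,\Gamma,L)$ for all $s$.

Suppose instead that $K_j\to\infty$ for some $u_j,G_j,s_j$. Choose a segment for which the quotient is at least $K_j/2$. Let $r_j$ be its length, $z_j$ the intermediate point, $d_j$ the value of $d$, and $\epsilon_jr_j$ the defect. Then $\epsilon_j\leq L$ and
\begin{align}\label{General-3}
\epsilon_jd_j^\alpha\geq\tfrac12K_j(r_j+s_j)^\alpha.
\end{align}
It follows that $r_j/d_j\to0$ and $r_j/\epsilon_j\to0$. The function $u_j(z_j+r_j\,\cdot)/(\epsilon_jr_j)$ has defect $1$ on a segment of length $1$ through the origin. By (\ref{General-3}), it is $4r(1+r)^\alpha$-convex on $B_{R_j}$, where $R_j=d_j/(2r_j)\to\infty$.

Subtract from it the affine function $\ell_j$ of Lemma \ref{Tilt-Lemma}, and call the result $v_j$. The slopes $p_j=\epsilon_jD\ell_j$ are bounded by Lemma \ref{Tilt-Lemma}(3). The function $v_j$ is a $(G_j',Lr_j/\epsilon_j)$-solution, where
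\begin{align*}
G_j'(x)(\xi,t)=G_j(z_j+r_jx)(\xi,\ p_j\cdot\xi+\epsilon_jt).
\end{align*}
Along a subsequence, $\epsilon_j\to\epsilon$, the forms $G_j'$ converge locally uniformly to a constant form $G'$, and $v_j$ epi-converges to a non-convex function $v$.

\medskip

{\bf Case 1:} $\epsilon>0$. Then the $v_j$ are uniformly Lipschitz and converge locally uniformly. So $v$ is a Lipschitz $(G',0)$-solution on $\R^n$. This contradicts Proposition \ref{Prop-Linear}.

\medskip

{\bf Case 2:} $\epsilon=0$. Then $G'$ is a positive definite form in $\xi$ alone. After a linear change of variables, $G'=G_0$ and the $v_j$ are $Cr(1+r)^\alpha$-convex. By Lemma \ref{Limit-Lemma}, $v$ is an entire solution for some $\Gamma^{(d)}$ on the affine hull of its domain. This contradicts Theorem \ref{Theorem-Liouville}.

\medskip

The claim is proved. Letting $s\to0$, we find that $u$ is $Cr^{1+\alpha}$-convex in $B_{3/4}$. For $t\leq\frac12$, Lemma \ref{Approx-Lemma}(1) then gives
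\begin{align*}
\frac{E_u(x,y;t)}{t}\leq\frac{E_u(x,y;2t)}{2t}+Ct^\alpha|x-y|^{1+\alpha}.
\end{align*}
Iterating and summing the geometric series, we get (\ref{General-1}). Divide (\ref{General-1}) by $t$ and let $t\to0$. This gives (\ref{General-2}) at points where $u$ is differentiable. The general case follows by taking limits and convex combinations.

For the last assertion, take $x_0$ as the origin and put $R=r^{\frac1{1+\alpha}}$. We may assume $R<\frac14$. Let $Q$ be the closed convex hull of $\partial u(B_r)$. Suppose that $Q$ contains a $k$-dimensional disc with centre $p$ and radius $\rho$, and let $\pi$ be the projection onto its directions. By (\ref{General-2}),
\begin{align*}
u(x)\geq u(0)+p\cdot x+\rho|\pi x|-Cr\quad\text{on }\overline B_R.
\end{align*}
By Lemma \ref{Cone-Lemma}(2) and compactness, there is $c=c(n,\Gamma,L)>0$ such that the form $|\pi\xi|^2-2c|\xi|^2$ belongs to $\Gamma(g_{x,q})$ for all $x$ and all $|q|\leq L$. Let
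\begin{align*}
\varphi(x)=p\cdot x+\frac\rho R\big(|\pi x|^2-c|x|^2\big).
\end{align*}
On $\partial B_R$ we have $u-\varphi\geq u(0)+c\rho R-Cr$. If $c\rho R>Cr$, then $u-\varphi$ has an interior minimum, and (b) gives $2c\rho/R\leq L$. In either case,
\begin{align*}
\rho\leq C(r/R+R)\leq Cr^{\frac\alpha{1+\alpha}}.
\end{align*}
The assertion follows by applying John's theorem to $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem-Curvature} and Corollary \ref{Corollary}]
Let $G(x)$ be the ambient metric at $(x,u(x))$. It satisfies (\ref{Structure}), and the induced metric of $M$ is $g_{x,Du(x)}$. The second fundamental form is $a(D^2u+b)$, where the positive function $a$, its inverse and the matrix $b$ are bounded in terms of $\sup|Du|$ and the ambient metric.

Put $\Lambda=\sup f$. If $\kappa-\Lambda\one_n\in\Gamma$, then concavity and homogeneity give
\begin{align*}
F(\kappa)\geq F(\kappa-\Lambda\one_n)+\Lambda>\Lambda.
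\end{align*}
So (\ref{Equation}) implies $\kappa\in\overline\Gamma$ and $\kappa-\Lambda\one_n\notin\Gamma$. Hence $u$ is a $(G,L)$-solution for a controlled constant $L$. The same holds for Lipschitz viscosity solutions, since the gradient of a test function at a contact point is bounded by the Lipschitz constant. For $X=(x,u(x))$ and $Y=(y,u(y))$, we have
\begin{align*}
\langle Y-X,\nu(X)\rangle=-a\big(u(y)-u(x)-Du(x)\cdot(y-x)\big).
\end{align*}
So Theorem \ref{Theorem-Curvature} follows from Theorem \ref{Theorem-General}.

For the corollary, we apply Theorem \ref{Theorem-General} in a small ball around $x$. For any Lipschitz function,
\begin{align*}
\limsup_{r\to0}\frac{u(x+r\xi)-u(x)}{r}\leq\max_{p\in\partial u(x)}p\cdot\xi.
\end{align*}
By (\ref{General-2}), the limit exists and equals the right hand side. By the last assertion of Theorem \ref{Theorem-General}, $\partial u(x)$ has dimension at most $k-1$. This proves the statement on blow-ups. It also shows that $u$ is differentiable at $x$ exactly when $\partial u(x)$ is a point, and $Du$ is then continuous at $x$ by the definition of $\partial u$.

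Finally, (\ref{General-1}) and its symmetric form give $E_u(x,y;t)\leq Ct(1-t)|x-y|^{1+\alpha}$. Alberti, Ambrosio and Cannarsa \cite{AAC} proved that for a function satisfying such an inequality, the set where the subdifferential has dimension at least $i$ is countably $\mathcal{H}^{n-i}$-rectifiable. We use this with $i=1$.
\end{proof}

\begin{rema}\label{Remark-Yamabe}
Theorem \ref{Theorem-General} also applies to Lipschitz viscosity solutions of
\begin{align*}
F\big(\lambda(\nabla^2u+A(x,u,\nabla u))\big)=f
\end{align*}
on a Riemannian manifold, with $f$ bounded and $A$ any locally bounded tensor. No structure condition on $A$ is needed. This includes the $\sigma_k$ Loewner-Nirenberg problem and the $\sigma_k$ Yamabe problem in the negative cone.
\end{rema}

\section{Hessian equations}

Here the viscosity inequalities have their usual meaning. A test function from above has Hessian in $\overline\Gamma$, and a test function from below with Hessian in $\Gamma$ satisfies $F\leq\Lambda$. In particular $u$ is a $(G_0,\Lambda)$-solution. The case $\Lambda=0$ is the equation $\lambda(D^2u)\in\partial\Gamma$.

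\begin{proof}[Proof of Theorem \ref{Theorem-Hessian}]
We may assume $\osc u\leq1$ and $\Lambda\leq1$. We first prove the Lipschitz bound by the method of \cite{IL}. Fix $x_0\in B_{3/4}$ and consider
\begin{align*}
u(x+\xi)-u(x)-64|x-x_0|^2-N(|\xi|-|\xi|^2),\quad |x-x_0|\leq\tfrac18,\ |\xi|\leq\tfrac18.
\end{align*}
If $N\geq10$, a positive maximum is attained in the interior, with $\xi\neq0$. Put $e=\xi/|\xi|$. By (\ref{Sums}), there are $A,B$ with $A+I\in\overline\Gamma$, $B-I\notin\Gamma$ and
\begin{align*}
A(\eta+se)-B(\eta)\leq129|\eta|^2-(2N-1)s^2.
\end{align*}
Hence $(A+I)(e)\leq2-2N$ and $B(\eta)\geq(A+I)(\eta+se)-131|\eta|^2$ for all $s$. For $N=N(\Gamma)$ large, Lemma \ref{Key-Lemma} with $\gamma=0$ gives $B-I\in\Gamma$, a contradiction. So $u$ is $N$-Lipschitz in $B_{3/4}$. Theorem \ref{Theorem-General}, applied in this ball, gives (\ref{Main-Hessian}).

Now let $u$ solve $\lambda(D^2u)\in\partial\Gamma$ in $\R^n$, with $u=o(|x|^{1+\alpha})$. Apply (\ref{Main-Hessian}) to $u(R\,\cdot)$ with $\Lambda=0$ and let $R\to\infty$. This shows that $u$ is convex. Proposition \ref{Prop-Linear} gives the stated form.
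\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem-Example}]
Fix $\delta\in(0,\frac14]$ with $2\delta<\alpha$, and an integer $m$ with $(m-3)\delta^2\geq21$. Let $n=2m$ and $J=\binom{2m}{m}$. Let $\Gamma$ be the cone on which every sum of $m$ entries is positive, and let
\begin{align*}
F(\lambda)=\frac1m\prod_{i_1<\cdots<i_m}(\lambda_{i_1}+\cdots+\lambda_{i_m})^{1/J}.
\end{align*}
For $(x,y)\in\R^m\times\R^m$, put $s=|x|$, $t=|y|$, $\rho=\sqrt{s^2+t^2}$ and
\begin{align*}
w=\frac{(st)^{1+\delta}}{\rho}.
\end{align*}

We show that $F(\lambda(D^2w))\geq c>0$ in $B_1$. By symmetry, assume $0<t\leq s$. The Hessian has the eigenvalues $w_s/s\geq\delta w/\rho^2$ and $w_t/t\geq\delta w/t^2$, each with multiplicity $m-1$. The other two eigenvalues are those of the Hessian in $(s,t)$. Along a unit vector $(\xi,\eta)$ of the $(s,t)$-plane,
\begin{align*}
\frac{w''}{w}=\Big((1+\delta)\frac\eta t+b\Big)^2-(1+\delta)\frac{\eta^2}{t^2}-(1+\delta)\frac{\xi^2}{s^2}-(\log\rho)'',
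\end{align*}
where $b=(1+\delta)\xi/s-(\log\rho)'$ satisfies $|b|\leq3/\rho$. The first two terms together are at least $-b^2/\delta$, and the last two are at least $-4/\rho^2$. So $w''\geq-10w/(\delta\rho^2)$.

By the choice of $m$, every sum of $m$ eigenvalues is at least $w$ in $B_1$, and every sum containing $w_t/t$ is at least $\delta w/t^2$. All but $m+1$ of the $J$ sums are of the second kind. Since $w\geq t^{1+2\delta}/2$ and $J\geq4(m+1)$, we get
\begin{align*}
F(\lambda(D^2w))^J\geq c\,t^{2(m+1)-(1-2\delta)J}\geq c.
\end{align*}
At points with $st=0$, no $C^2$ function touches $w$ from above. Hence a multiple $Cw$ is a viscosity subsolution of $F=1$ in $B_1$.

By \cite{HL}, the Dirichlet problem for $F(\lambda(D^2u))=1$ in a ball with continuous boundary data has a continuous viscosity solution, which is the largest subsolution with these data. Let $u$ be the solution with boundary data $Cw$. Then $u\geq Cw$. The smooth function $C(|y|^2+\epsilon)^{(1+\delta)/2}$ dominates $u$ on $\partial B_1$. Its Hessian has $m$ zero eigenvalues, so it cannot touch $u$ from above, even after adding a constant. Hence $u\leq C|y|^{1+\delta}$, and similarly $u\leq C|x|^{1+\delta}$.

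Thus $u$ vanishes on both coordinate $m$-planes. For $|x|=|y|=r$ small,
\begin{align*}
E_u\big((2x,0),(0,2y);\tfrac12\big)=u(x,y)\geq cr^{1+2\delta}.
\end{align*}
On the other hand, (\ref{Main-Hessian}) at the midpoint would bound the left hand side by $Cr^{1+\alpha}$. This is impossible as $r\to0$.
\end{proof}

\begin{rema}
The proof shows that for the cone of $m$-convex hypersurfaces in dimension $n=2m$, the best exponent in Theorem \ref{Theorem-Hessian} is positive but at most $C/\sqrt n$.
\end{rema}

\end{document}
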